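\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\K}{{\bf K}}
\newcommand{\kk}{{\bf k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}

\title[The Solovay--Kitaev exponent]{The Solovay--Kitaev exponent is one outside a set of dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

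\begin{document}

\begin{abstract}
Let $g_1,\ldots,g_k$ generate a dense subgroup of a compact connected simple Lie group $G$. We prove that words of length $(\log 1/\delta)^{1+o(1)}$ in these elements are $\delta$-dense in $G$, unless the tuple belongs to a subset of $G^k/G$ of Hausdorff dimension zero. The exponent is optimal. As a consequence, the support of a lazy symmetric random walk by Euclidean isometries is locally $\exp(-l^{1-o(1)})$-dense after $l$ steps, under natural non-degeneracy conditions, as soon as one rotation in the group avoids a fixed zero-dimensional set of conjugacy classes.
\end{abstract}

\maketitle

\section{Introduction}\label{sc_intro}

Choose isometries $X_1,X_2,\ldots$ of $\R^d$ independently according to a finitely supported probability measure $\mu$, and let $Y_l=X_l\cdots X_1(x_0)$ be the resulting walk from a point $x_0$. The variable $Y_l$ takes at most exponentially many values, so it cannot fill space on scales smaller than $e^{-Cl}$. We ask how close to this limit it comes.

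The study of such walks, and of their analogues on the sphere, began with Arnold and Krylov \cite{AK}. Varj\'u \cite{V-Euc} proved a Local Limit Theorem that is valid down to the scale $e^{-cl^{1/4}}$ when the closure of the rotation group is semi-simple. The exponent $1/4$ comes from our limited knowledge of dense subgroups of compact Lie groups, which we now recall.

Let $G$ be a compact connected Lie group with simple Lie algebra, and fix a bi-invariant Riemannian metric on it. We call $g=(g_1,\ldots,g_k)\in G^k$ {\em dense} if it generates a dense subgroup. Its {\em diameter} $\ell_g(\delta)$ is the least $n$ such that the products of at most $n$ elements $g_i^{\pm1}$ form a $\delta$-dense subset of $G$. Counting words shows that $\ell_g(\delta)\ge c\log(1/\delta)$. The spectral gap conjecture predicts that this is the true order of magnitude for every dense tuple, see \cite{HRC}. The published upper bounds are of two kinds.

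Those of the first kind are sharp, but they need arithmetic hypotheses. Bourgain and Gamburd \cite{BG1}, \cite{BG2} and Benoist and de Saxc\'e \cite{BdS} proved the spectral gap for tuples with algebraic entries. Their method requires a Diophantine condition. Gamburd, Jakobson and Sarnak \cite{GJS} asked whether such a condition holds for almost every tuple. The estimate of Kaloshin and Rodnianski \cite{KR} in this direction is too weak for the method.

Those of the second kind apply to all dense tuples, but they lose a power of the logarithm. The Solovay--Kitaev theorem \cite{Kit}, \cite{DN} gives $\ell_g(\delta)=O(\log^\alpha(1/\delta))$ for a constant $\alpha$. Kuperberg \cite{Kup} showed that any $\alpha>1.44042\ldots$ is admissible, and Yehuda \cite{Yeh} recently lowered this constant for $\SU(2)$.

We prove that every $\alpha>1$ is admissible outside a set of tuples of Hausdorff dimension zero. We begin with two consequences that are simpler to state. The spaces $G/G$ and $G^k/G$ of orbits under (simultaneous) conjugation carry the quotient metrics. For $G=\SO(3)$, the first one is the interval $[0,\pi]$ of rotation angles.

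\begin{thm}\label{th_one}
There is a set $\ZZ_G\subset G/G$ of Hausdorff dimension $0$ with the following property. If a dense tuple $g$ generates a group that contains an element whose conjugacy class is not in $\ZZ_G$, then
\begin{equation}\label{eq_goal}
\ell_g(\delta)=(\log 1/\delta)^{1+o(1)}\qquad\text{as }\delta\to0.
\end{equation}
\end{thm}

Thus a single rotation angle outside a fixed zero-dimensional set is enough in $\SO(3)$. The other angles and the axes are arbitrary, provided that the group is dense.

\begin{thm}\label{th_euclid}
Let $d=3$ or $d\ge5$. Let $\mu$ be a finitely supported symmetric probability measure on the orientation preserving isometries of $\R^d$ that charges the identity. Suppose that the elements of its support have no common fixed point, and that their rotation parts generate a dense subgroup of $\SO(d)$ containing an element whose class is not in $\ZZ_{\SO(d)}$. Then for every $\eta>0$ and all sufficiently large $l$, each point of the unit ball around $x_0$ is within $\exp(-l^{1-\eta})$ of the support of $Y_l$.
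\end{thm}

We call a dense tuple {\em exceptional} if \eqref{eq_goal} fails for it. Our main result is the following.

\begin{thm}\label{th_main}
For every $G$ as above and every $k\ge2$, the conjugacy classes of exceptional $k$-tuples form a subset of $G^k/G$ of Hausdorff dimension $0$.
\end{thm}

The space $G^k/G$ has dimension $(k-1)\dim G$. The theorem gives \eqref{eq_goal} at almost every dense tuple with respect to any measure on this space that vanishes on zero-dimensional sets. The measure may be carried by a fractal, or by a subvariety along which the generators satisfy relations. Zero-dimensional exceptional sets appear in the work of Hochman \cite{Hoc} on self-similar measures and of Varj\'u \cite{V-Dio} on the affine group, in both cases for one-parameter families. There they contain the parameters at which exponential separation fails. We neither prove nor use any Diophantine property.

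We should also say what is not proved. We do not know whether exceptional tuples exist, and we do not remove the $o(1)$. The proof gives no efficient algorithm for finding the words. Finally, our results concern the support of the walk and not its probabilities. They do not imply a spectral gap, nor a Local Limit Theorem on the scale of Theorem \ref{th_euclid}.

\section{Notation and plan of the proof}\label{sc_nota}

Let $F$ be the free group on $s_1,\ldots,s_k$. We write $|w|$ for the length of $w\in F$ and $w(g)$ for its value at $g\in G^k$. Let $\fg$ be the Lie algebra of $G$ with an invariant inner product. We write $\|\cdot\|$ for the operator norm on $\fg_\C$, and $|X|=\|\ad X\|$ for $X\in\fg$.

In Sections \ref{sc_nota}--\ref{sc_val}, elements of $G$ enter only through the adjoint representation, and we omit the symbol $\Ad$ when we treat them as matrices. For example, $\|x-x'\|$ means $\|\Ad x-\Ad x'\|$. The {\em depth} of $x\in G$ is
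\[
\dep(x)=-\log\|x-1\|,
\]
and the depth of a word at $g$ is the depth of its value. It may be infinite.

Let $\Delta(a)=\Delta_g(a)$ be the least $n\ge1$ such that for every $x\in G$ there is a word with $|w|\le n$ and $\|w(g)-x\|\le e^{-a}$. If $z$ is the order of the center of $G$, then every element of $G$ is a $z$th power, whence $\ell_g(Ce^{-a})\le z\Delta_g(a)$. Therefore an exceptional tuple satisfies
\begin{equation}\label{eq_exc}
\limsup_{a\to\infty}\frac{\log\Delta_g(a)}{\log a}>1.
\end{equation}

The proof is organized around the following notion. We say that $g$ has an {\em $(m,R,K)$-gap at scale $a$} if no word of length at most $m\Delta_g(a)$ has depth in the interval $[Ra,Ka]$. One should think of $K$ as very large, so that a word of this length whose depth is at least $Ra$ is practically a relation.

In Section \ref{sc_comm} we show that exceptional tuples have gaps with $R=m^\gamma$ for some $\gamma<1$, and with $K$ arbitrarily large. The reason is that a short word with depth in the gap could be used to approximate all elements of $G$ efficiently. The approximation scheme is a form of Kuperberg's ``zigzag golf'' \cite{Kup}.

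In Section \ref{sc_val} we show that tuples with such gaps cannot accumulate. If many of them are close together, then they have the same relations, and in a suitable limit these relations hold along a whole curve of tuples. By the pigeonhole principle, words of length $m\Delta(a)$ define at most $\exp(O(m^\gamma a))$ different functions on this curve.

On the other hand, a function on a curve has a degree as well as a size. Commutators of length $O(M^2\Delta(a))$ reach only $M$ different sizes, and this is the source of the loss in the Solovay--Kitaev argument. However, they reach $M^2$ different pairs (size, degree), so on a curve the loss disappears. In this way we construct $\exp(m^{1-o(1)}a)$ different functions, which is a contradiction.

Section \ref{sc_coord} contains some preparations. Theorems \ref{th_main} and \ref{th_one} are proved in Section \ref{sc_proof} and Theorem \ref{th_euclid} in Section \ref{sc_euclid}. The letters $c$ and $C$ denote positive constants whose values may change between occurrences.

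\section{Local coordinates and cocycles}\label{sc_coord}

We first introduce coordinates transversal to the conjugacy classes. Let $g^0$ be a dense tuple. It fixes no non-zero vector of $\fg$, hence the map $\xi\mapsto(\Ad(g_i^0)\xi-\xi)_i$ from $\fg$ to $\fg^k$ is injective. Put $b=(k-1)\dim G$, and let $t\mapsto(X_i(t))_i$ be a linear isomorphism from $\R^b$ onto a complement of its image. We extend it to $\C^b$, on which we use the maximum norm, and scale it so that $\|\ad X_i(t)\|\le|t|$. Put
\[
g(t)=\big(\exp(X_i(t))g_i^0\big)_{i=1}^k .
\]
By the inverse function theorem, the conjugates of the tuples $g(t)$, with $t$ in any neighborhood of $0$, cover a neighborhood of $g^0$ in $G^k$.

We abbreviate $w(g(t))$ to $w(t)$, and we apply the terminology of Section \ref{sc_nota} to $t$ in place of $g(t)$. The matrix $w(t)$ extends to an entire function on $\C^b$ whose values are automorphisms of $\fg_\C$. Since $\ad X_i(t)$ is skew-symmetric for real $t$, we have
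\begin{equation}\label{eq_lip}
\|w(t)-w(t')\|\le|w|\,|t-t'|,\qquad \|w(t+x)\|\le e^{|w||x|}
\end{equation}
for $t,t'\in\R^b$ and $x\in\C^b$.

For fixed $t$, the logarithmic derivative in the direction $x\in\C^b$,
\[
c_x(w)=(\partial_xw)(t)\,w(t)^{-1}\in\ad\fg_\C,
\]
satisfies $c_x(ww')=c_x(w)+w(t)c_x(w')w(t)^{-1}$. By our choice of the complement and by continuity, there are $\kappa>0$ and a ball $U\subset\R^b$ around $0$ such that
\begin{equation}\label{eq_trans}
\max_i\|c_x(s_i)+s_i(t)\xi s_i(t)^{-1}-\xi\|\ge\kappa|x|
\end{equation}
for all $t\in U$, $x\in\C^b$ and $\xi\in\ad\fg_\C$. We call $U$, together with the map $g(\cdot)$, a {\em slice}. The conjugacy classes of dense tuples are covered by the images of countably many slices, and the maps $U\to G^k/G$ are Lipschitz.

The next lemma shows that a cocycle which is far from the coboundaries is detected by a word whose value is close to the identity. It is the usual averaging proof that compact groups have no first cohomology.

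\begin{lem}\label{lm_cocycle}
Let $g\in G^k$. Let $\rho$ be a representation of $G$ by isometries of a finite dimensional normed space $V$, and let $c:F\to V$ satisfy $c(ww')=c(w)+\rho(w(g))c(w')$. Let $\sigma:G\to F$ be a Borel map with finitely many values. Then there is $\xi\in V$ such that for all $w\in F$,
\[
|c(w)+\rho(w(g))\xi-\xi|\le\max_{x\in G}|c(z_{w,x})|,
\quad\text{where}\quad z_{w,x}=\sigma(w(g)x)^{-1}w\,\sigma(x).
\]
\end{lem}
\begin{proof}
We apply $c$ to the identity $w\sigma(x)=\sigma(w(g)x)z_{w,x}$ and get
\[
|c(w)+\rho(w(g))c(\sigma(x))-c(\sigma(w(g)x))|=|c(z_{w,x})|.
\]
Now integrate over the Haar probability measure and put $\xi=\int c(\sigma(x))dx$.
\end{proof}

We will always choose $\sigma(x)$ to be a word of length at most $n$ whose value is within $\delta$ of $x$, for a bi-invariant distance. Then $|z_{w,x}|\le2n+|w|$, and the value of $z_{w,x}$ is within $2\delta$ of $1$.

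\section{Estimates using commutators}\label{sc_comm}

Throughout this section $g$ is a fixed dense tuple, on which all constants may depend. Our aim is the following statement.

\begin{prp}\label{pr_gap}
We have $\Delta_g(a)\le a^C$ for large $a$. If $g$ is exceptional, then there are $0<\gamma<1$ and $m_0$ with the following property. For all $m\ge m_0$ and $K\ge1$, there are infinitely many integers $a>0$ such that $g$ has an $(m,m^\gamma,K)$-gap at scale $a$.
\end{prp}

We need two elementary facts about $G$. We write $[u,u']=uu'u^{-1}u'^{-1}$.

\begin{lem}\label{lm_comm}
There is $C_1$ such that the following holds. If $u,u'$ are words of finite depth at least $C_1$, then there is a word $h$ with $|h|\le C_1$ and
\[
|\dep([u,hu'h^{-1}])-\dep(u)-\dep(u')|\le C_1.
\]
\end{lem}
\begin{proof}
The orbit of a non-zero vector spans $\fg$, and $\fg$ has trivial center. By compactness and the density of $g$, there are $c>0$ and a finite set of words such that for all $X,X'\in\fg$, one of these words $h$ satisfies $|[X,\Ad(h(g))X']|\ge c|X||X'|$. We apply this to the logarithms of the matrices $u(g)$ and $u'(g)$. The claim follows, because for small $X,Y$ we have
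\[
\|[\exp X,\exp Y]-1\|=|[X,Y]|+O\big(|X||Y|(|X|+|Y|)\big).\qedhere
\]
\end{proof}

\begin{lem}\label{lm_span}
There is $N$ such that whenever $X,Y\in\fg$ and $|Y|\le|X|$, the vector $Y$ is a sum of at most $N$ vectors $\pm\Ad(x)X$ with $x\in G$.
\end{lem}
\begin{proof}
Let $|X_0|=1$. The subspaces $\Ad(x)[\fg,X_0]$ span $\fg$. Hence there are $x_1,\ldots,x_r\in G$ such that the map
\[
(y_1,\ldots,y_r)\mapsto\sum_i\big(\Ad(y_i)X-\Ad(x_i)X\big)
\]
is a submersion at $(x_1,\ldots,x_r)$ for $X=X_0$. Its image then contains a fixed ball around $0$ for all $X$ near $X_0$. The unit ball is a sum of finitely many copies of this ball. We conclude by the compactness of the unit sphere and by scaling.
\end{proof}

These two facts allow us to turn a single word of large depth into a fine net.

\begin{lem}\label{lm_steer}
There is $C$ such that the following holds. If $M\ge1$ is an integer and $u$ is a word of finite depth $D\ge CM$, then
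\[
\Delta(MD)\le CM\big(\Delta(4D)+M^2|u|\big).
\]
\end{lem}
\begin{proof}
We may assume that $M>4$. Put $u_1=u$. For $2\le j\le M+1$, let $u_j$ be the commutator that Lemma \ref{lm_comm} produces from $u_{\lfloor j/2\rfloor}$ and $u_{\lceil j/2\rceil}$. Write $D_j=\dep(u_j)$. By induction,
\[
|D_j-jD|\le C_1(j-1)\le D/4,
\]
and $|u_j|\le4^r(|u|+2C_1)-2C_1$ when $j\le2^r$. In particular, $|u_j|\le CM^2|u|$.

Let $3\le j\le M$, and let $y\in G$ have depth at least $D_j$. Write the matrices $y$ and $u_j(g)$ as $\exp(\ad Y)$ and $\exp(\ad X)$ with $X,Y$ small. Then $|Y|\le|X|$. By Lemma \ref{lm_span}, a product of at most $N$ elements $x\,u_j(g)^{\pm1}x^{-1}$ is within $O(e^{-2D_j})$ of $y$. We replace each $x$ by a word of length at most $\Delta(2D)$ that approximates it within $e^{-2D}$. This changes the product by $O(e^{-D_j-2D})$. Since $D_j\ge2D$, we obtain a word $w$ such that
\[
|w|\le N\big(2\Delta(2D)+CM^2|u|\big),\qquad \dep(y\,w(g)^{-1})\ge D_j+2D-C\ge D_{j+1}.
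\]

Any element of $G$ can be brought to depth at least $4D\ge D_3$ by multiplying it with a word of length at most $\Delta(4D)$. After the above step for $j=3,\ldots,M$, its depth is at least $D_{M+1}\ge MD$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_gap}]
For large $a$, some word of length at most $\Delta(a)$ has depth between $a/5$ and $a/4$. Lemma \ref{lm_steer} with $M=10$ gives $\Delta(2a)\le C\Delta(a)$, which proves the first claim.

Put $f(j)=\log_2\Delta(2^j)$ and
\[
S(i)=\limsup_{j\to\infty}\big(f(j+i)-f(j)\big).
\]
The function $S$ is finite and subadditive, so $\beta=\lim S(i)/i$ exists. For each $i\ge1$ we have $f(j)\le(S(i)+1)j/i+O_i(1)$. Hence $\limsup f(j)/j\le\beta$, and $\beta>1$ by \eqref{eq_exc}. We put
\[
\gamma=\frac2{1+\beta},\qquad\tau=\frac{\beta-1}4,
\]
so that $1/\gamma+2\tau=\beta$. We fix $0<\eta<1$ such that
\begin{equation}\label{eq_eta}
(1+\tau)(\beta-\eta)>\tau+\beta+\eta.
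\end{equation}

We select scales from which $\Delta$ grows regularly, in the manner of Pliss's lemma. Let $T\ge1$ be an integer. For all $j$ that are sufficiently large depending on $T$, we have
\begin{equation}\label{eq_up}
f(j+i)-f(j)\le S(i)+1\le(\beta+\eta)i+C\qquad(0\le i\le T),
\end{equation}
where $C$ does not depend on $T$. We claim that infinitely many $j$ also satisfy
\begin{equation}\label{eq_low}
f(j+i)-f(j)\ge(\beta-\eta)i\qquad(0\le i\le T).
\end{equation}
Otherwise, from each large $j$ we could make a step of length at most $T$ on which the slope of $f$ is less than $\beta-\eta$. Concatenating such steps would give $S(i)\le(\beta-\eta)(i+T)$ for all $i$, contrary to the definition of $\beta$.

Now let $m\ge1$ and $K\ge1$ be given. Take $T\ge(1+\tau)\log_2K+3$, and let $a=2^j$, where $j$ is large and satisfies \eqref{eq_up} and \eqref{eq_low}. Suppose that a word $u$ with $|u|\le m\Delta(a)$ has depth $D=ra$, where $m^\gamma\le r\le K$. We use Lemma \ref{lm_steer} with $M=\lceil r^\tau\rceil$. We have $M^2|u|\le4r^\beta\Delta(a)$, and $\Delta(4D)\le Cr^{\beta+\eta}\Delta(a)$ by \eqref{eq_up}. Together with \eqref{eq_low}, this gives
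\[
(r^{1+\tau}/2)^{\beta-\eta}\Delta(a)\le\Delta(MD)\le Cr^{\tau+\beta+\eta}\Delta(a).
\]
By \eqref{eq_eta}, $r$ is bounded by a constant that is independent of $m$ and $K$. This is impossible if $m$ is large enough.
\end{proof}

\section{Estimates using valuations}\label{sc_val}

In this section we prove that only boundedly many well separated tuples with gaps can lie in one small ball. It is essential that $m$ is chosen before $A$ in the following statement.

\begin{prp}\label{pr_isol}
Let $U$ be a slice and let $0<\gamma<1$. There are arbitrarily large integers $m$ such that, with $R=m^\gamma$, for every $A>0$ there is an integer $K\ge1$ with the following property.

Let $a\ge K$ and $n\le e^{\sqrt a}$. Suppose that each of the points $t^1,\ldots,t^K\in U$ satisfies $\Delta(a)=n$ and has an $(m,R,K)$-gap at scale $a$. Then it is not possible that
\begin{equation}\label{eq_cluster}
e^{-Aa}\le|t^h-t^{h'}|\le e^{-(R+1)a}\qquad\text{for all }h\ne h'.
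\end{equation}
\end{prp}

We specify $m$ at once. Fix an integer $M\ge2$ such that $(2M^2)^\gamma<M^2-1$, and put
\begin{equation}\label{eq_m}
m=162M^2(2M^2)^J.
\end{equation}
Here $J$ is any integer that is so large that
\begin{equation}\label{eq_J}
(M^2-1)^J>10(R+1)\dim G.
\end{equation}

Until the end of the section we assume that the conclusion fails for this $m$ and some $A$. Then for each $i\ge1$ we have a counterexample with $K=i$. We denote it by $a_i,n_i,t_i^1,\ldots,t_i^i$, and we write $t_i=t_i^1$.

\subsection{Passing to a limit}\label{sc_limit}

Fix a non-principal ultrafilter $\omega$ on the positive integers. The phrase ``for almost all $i$'' refers to $\omega$. For a sequence $x=(x_i)$ of complex numbers, put
\[
\nu(x)=\lim_\omega\frac{-\log|x_i|}{a_i}\in[-\infty,\infty].
\]
The sequences with $\nu>-\infty$, modulo those with $\nu=\infty$, form a field $\K$, which is complete with respect to the valuation $\nu$. This is Robinson's asymptotic field, see \cite{LR}, \cite[Section 6]{Luo}. Its value group is $\R$. We write $\OO$ for its valuation ring, $\fm$ for the maximal ideal and $\kk$ for the residue field. The constant sequences embed $\C$ in $\OO$ and in $\kk$. The valuation of a matrix is the least valuation of its entries in a fixed basis of $\fg$. Let $\pi=(e^{-a_i/2})$, so that $\nu(\pi)=1/2$.

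Let $\TT$ be the ring of power series in $y=(y_1,\ldots,y_b)$ with coefficients in $\OO$ whose valuations tend to infinity. These series converge on $\OO^b$.

The {\em cost} of a sequence of words $w=(w_i)$ is $\sup|w_i|/n_i$. The sequences of finite cost form a group $\Gamma$. For $w\in\Gamma$, we write $w(t)$ for the matrix over $\OO$ defined by $(w_i(t_i))$.

Let $w\in\Gamma$ and put $N_i=\max(1,|w_i|)$. Then $N_i=e^{o(a_i)}$, because $n_i\le e^{\sqrt{a_i}}$. By \eqref{eq_lip} and Cauchy's inequalities, the Taylor coefficients of degree $r$ of $x\mapsto w_i(t_i+x)$ have norm at most $eN_i^r$. Hence they define matrices over $\OO$. After the substitution $x=\pi y$, the Taylor series becomes a matrix
\begin{equation}\label{eq_Phi}
\Phi(w)\in w(t)+\pi c_y(w)w(t)+\pi^2\Mat(\TT).
\end{equation}
Here $c_y(w)$ is the matrix of linear forms in $y$, with coefficients in $\OO$, that is defined by the logarithmic derivatives of Section \ref{sc_coord}.

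Identities between Taylor series pass to the limit coefficient by coefficient. Therefore $\Phi$ is a homomorphism from $\Gamma$ to the automorphism group of the Lie algebra $\fg\otimes\TT$. Moreover, if a point of $\OO^b$ is represented by vectors $y^{(i)}\in\C^b$, then the value of $\Phi(w)$ at this point is represented by $w_i(t_i+e^{-a_i/2}y^{(i)})$. Indeed, $|y^{(i)}|\le e^{a_i/4}$ for almost all $i$, so the sum of the terms of degree at least $r$ has valuation at least $r/4$.

For each $h\ge1$, the vectors $e^{a_i/2}(t_i^h-t_i)$, $i\ge h$, represent a point of $\OO^b$. These points are distinct by \eqref{eq_cluster}. Let $E$ be the infinite set that they form, and let $I\subset\TT$ be the ideal of series vanishing on $E$.

\subsection{A second direction in the value group}

The next lemma expresses the fact that the zero set of $I$ contains a curve. It provides a valuation that measures first the size of a function and then its degree.

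\begin{lem}\label{lm_val}
There are a field $\Omega\supset\K$, an extension of $\nu$ to a valuation of $\Omega$ with values in an ordered Abelian group containing $\R$, and a homomorphism of $\OO$-algebras $\psi:\TT\to\Omega$ such that
\begin{enumerate}
\item $\psi(I)=0$,
\item $\nu(\psi(f))>-r$ for all $f\in\TT$ and all real $r>0$,
\item $\nu(\psi(y_j))<0$ for some $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B=\TT/I$, which is a ring of $\OO$-valued functions on $E$. We first show that for some $j$, the image of $y_j$ in $B/\fm B$ is not a root of any non-zero polynomial over $\kk$.

Suppose otherwise. Then there are monic polynomials $P_j$ over $\OO$ and a non-zero $\varpi\in\fm$ such that $P_j(y_j)\in\varpi B$ for all $j$. Let $B_0$ be the $\OO$-span of the finitely many monomials whose degree in each $y_j$ is less than $\deg P_j$. Every element of $\TT$ is a polynomial modulo $\varpi\TT$, so division with remainder gives $B=B_0+\varpi B$. By iteration, $B=B_0+\varpi^rB$ for all $r$. Let $E'\subset E$ be finite. Linear subspaces of $\K^{E'}$ are closed, hence the restrictions of $B_0$ and $B$ to $E'$ have the same $\K$-span. This span is $\K^{E'}$ by polynomial interpolation. Thus $|E'|\le\prod\deg P_j$, which is absurd, since $E$ is infinite.

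Fix $j$ as above. The elements $P(y_j)$, where $P$ is a polynomial over $\OO$ with non-zero reduction, form a multiplicative set disjoint from $\fm B$. Let $\fq\supset\fm B$ be a prime ideal disjoint from this set, and let $\fp\subset\fq$ be a minimal prime of $B$. A minimal prime consists of zero divisors, so $\fp\cap\OO=0$. Let $\Omega$ be the fraction field of $B/\fp$, and let $\psi$ be the natural map.

By Chevalley's theorem \cite[Theorem 10.2]{Mat}, there is a valuation ring $V\supset B/\fp$ of $\Omega$ whose maximal ideal meets $B/\fp$ in $\fq/\fp$. The residue $\bar y_j$ of $\psi(y_j)$ is transcendental over $\kk$. By the same theorem, the residue field of $V$ has a valuation ring that contains $\kk$ and has $1/\bar y_j$ in its maximal ideal. Its preimage $\OO'\subset V$ is a valuation ring of $\Omega$, and the maximal ideal of $\OO'$ contains that of $V$, see \cite[Theorem 10.1]{Mat}.

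We have $\OO'\cap\K=\OO$, so the valuation attached to $\OO'$ can be taken to extend $\nu$. Property (3) holds because $\psi(y_j)\notin\OO'$. Property (2) holds because $\varpi\psi(f)$ is in the maximal ideal of $V$ for every $\varpi\in\fm$.
\end{proof}

We keep the notation $\OO'$ for the valuation ring of $\Omega$, and we write $\kk'\supset\kk$ for its residue field. Let $\varphi(w)=\psi(\Phi(w))$. By \eqref{eq_Phi} and property (2), we have $\nu(\varphi(w)-w(t))>1/3$. Thus $\varphi$ is a homomorphism from $\Gamma$ to the automorphism group of $\fg\otimes\OO'$. Since $\Delta_{t_i}(a_i)=n_i$, for every sequence $x=(x_i)$ in $G$ there is $w\in\Gamma$ of cost at most $1$ such that
\begin{equation}\label{eq_net}
\nu(\varphi(w)-x)>1/3.
\end{equation}

Let $\Gamma_1$ be the subgroup of those $w\in\Gamma$ for which $\nu(w):=\nu(\varphi(w)-1)$ is positive. If $w\in\Gamma_1$ and $\varphi(w)\ne1$, then we can write $\varphi(w)=1+\varpi X$ with $\nu(\varpi)=\nu(w)$ and $\nu(X)=0$. As $\varphi(w)$ preserves the bracket, the reduction of $X$ is a non-zero derivation of $\fg\otimes\kk'$. It is therefore equal to $\ad\xi$ for a unique $\xi\ne0$. We call the line $\kk'\xi$ the {\em direction} of $w$.

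The following rules are immediate from multiplying out. They say that the associated graded object of $\varphi(\Gamma_1)$ is a Lie ring, as in Lazard's theory of filtered groups.
\begin{itemize}
\item[$(R1)$] Inversion and conjugation by elements of $\Gamma_1$ preserve valuations and directions. Conjugation by an element that satisfies \eqref{eq_net} for a constant sequence $x\in G$ preserves valuations and acts on directions by $\Ad(x)$.
\item[$(R2)$] If one factor of a product in $\Gamma_1$ has strictly smaller valuation than the others, then the product has the valuation and the direction of this factor.
\item[$(R3)$] If $u$ and $u'$ have directions $\kk'\xi$ and $\kk'\xi'$ with $[\xi,\xi']\ne0$, then $[u,u']$ has valuation $\nu(u)+\nu(u')$ and direction $\kk'[\xi,\xi']$.
\end{itemize}

The hypothesis of $(R3)$ can always be arranged by a conjugation.

\begin{lem}\label{lm_generic}
For any non-zero $\xi,\xi_1,\ldots,\xi_r\in\fg\otimes\kk'$, there is $x\in G$ such that $[\xi_j,\Ad(x)\xi]\ne0$ for all $j$.
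\end{lem}
\begin{proof}
The algebra $\fg_\C$ is simple, so $\Ad(G)$ spans all its linear endomorphisms by Burnside's theorem. Hence $\Ad(G)\xi$ spans $\fg\otimes\kk'$, and none of the maps $x\mapsto[\xi_j,\Ad(x)\xi]$ vanishes identically. Each of them is a real analytic map from the connected manifold $G$ to a finite dimensional $\C$-subspace of $\fg\otimes\kk'$. Their zero sets therefore have measure zero.
\end{proof}

\begin{lem}\label{lm_two}
There are $u,u'\in\Gamma_1$ of cost at most $3$ whose valuations are $\alpha=1/4$ and $\alpha'=1/2+\lambda$, where $\lambda<0$ and $\lambda>-r$ for all real $r>0$.
\end{lem}
\begin{proof}
Fix a non-zero $\xi_0\in\fg$. We obtain $u$ from \eqref{eq_net} with $x_i=\exp(e^{-a_i/4}\xi_0)$.

Let $Z$ be the set of $z\in\Gamma$ of cost at most $3$ such that $\nu(z(t)-1)\ge1$. Let $x=(x_i)\in\OO^b$ have non-zero reduction. By Lemma \ref{lm_cocycle} and \eqref{eq_trans}, there are words $z_i$ with
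\[
|z_i|\le2n_i+1,\qquad\|z_i(t_i)-1\|\le2e^{-a_i},\qquad\|c_{x_i}(z_i)\|\ge\kappa|x_i|.
\]
Then $z=(z_i)\in Z$, and $c_x(z)$ has non-zero reduction.

Thus the reductions of the linear forms that occur as entries of the matrices $c_y(z)$, $z\in Z$, have no common zero in $\kk^b$ other than $0$. It follows that each $y_j$ is an $\OO$-linear combination of such entries plus a linear form with coefficients in $\fm$. By (2) in Lemma \ref{lm_val}, the image of the latter form under $\psi$ has positive valuation. By (3), there is then $u'\in Z$ such that $\lambda:=\nu(\psi(c_y(u')))<0$. By (2) again, $\lambda>-r$ for all real $r>0$. Finally, \eqref{eq_Phi} gives
\[
\Phi(u')\in1+\pi c_y(u')+\pi^2\Mat(\TT),
\]
whence $\nu(u')=1/2+\lambda$.
\end{proof}

No non-zero integer multiple of $\lambda$ is real. Hence the elements $s\alpha+q\alpha'$, with $s\in\R$ and $q\in\Z$, are pairwise distinct.

\begin{lem}\label{lm_grid}
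Let $p,q\ge0$ be integers, not both zero. There is an element of $\Gamma_1$ of valuation $p\alpha+q\alpha'$ and of cost at most $20(p+q)^2-2$.
\end{lem}
\begin{proof}
We show by induction on $r$ that the cost can be taken to be at most $5\cdot4^r-2$ when $p+q\le2^r$. This suffices, as we may take $2^r<2(p+q)$. The case $r=0$ is Lemma \ref{lm_two}. If $2\le p+q\le2^r$, then $(p,q)$ is the sum of two pairs to which the case $r-1$ applies. We conjugate one of the two resulting elements by an element of cost at most $1$, using Lemma \ref{lm_generic} and $(R1)$, so that $(R3)$ applies. The commutator has cost at most $4(5\cdot4^{r-1}-2)+4\le5\cdot4^r-2$.
\end{proof}

\subsection{Many words with distinct values}

We now distinguish words by their valuations, counting in the plane spanned by $\alpha$ and $\alpha'$. Valuations of higher rank are used for counting in a similar spirit by Okounkov \cite{Oko}.

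A {\em family} is a sequence of finite sets $Q_i$ together with maps $W_i:Q_i\to F$. Its {\em cost} is the supremum of $|W_i(\zeta)|/n_i$ over all $i$ and all $\zeta\in Q_i$. A sequence $\zeta=(\zeta_i)$ with $\zeta_i\in Q_i$ defines a {\em member} $W(\zeta)=(W_i(\zeta_i))$. We call two such sequences {\em distinct} if they differ for almost all $i$. Put
\[
P_j=\{s\alpha+q\alpha':s\in\R,\ q\in\Z,\ 0\le s,q<M^j\}.
\]
We say that a family of finite cost is {\em of level $j$} if its members belong to $\Gamma_1$ and there is a finite set $\Xi$ of lines in $\fg\otimes\kk'$ with the following property. For any distinct $\zeta$ and $\zeta'$, the quotient $W(\zeta)^{-1}W(\zeta')$ has valuation in $P_j$ and direction in $\Xi$.

\begin{lem}\label{lm_family}
For every $j\ge0$, there is a family of level $j$ and of cost at most $81M^2(2M^2)^j$ such that
\[
\log|Q_i|\ge(M^2-1)^ja_i/10\qquad\text{for all }i.
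\]
\end{lem}
\begin{proof}
For $j=0$, let $Q_i$ be the set of integers in $[0,e^{a_i/10}]$. Let $W_i(\zeta)$ be a word of length at most $n_i$ whose value at $t_i$ is within $e^{-a_i}$ of $\exp(\zeta e^{-a_i/5}\xi_0)$. As in \eqref{eq_net}, the image of each member under $\varphi$ agrees with the corresponding sequence of exponentials up to an error of valuation greater than $1/3$. Hence the members lie in $\Gamma_1$. For distinct sequences, the quotient has direction $\kk'\xi_0$ and a real valuation in $[1/10,1/5]\subset P_0$. The cost is at most $1$.

Suppose that $(Q_i,W_i)$ is a family of level $j$ and of cost at most $L_j$, with set of directions $\Xi$. Enumerate the pairs of integers $(p,q)\ne(0,0)$ with $0\le p,q<M$ as $(p_r,q_r)$, where $1\le r\le M^2-1$. By Lemmata \ref{lm_grid} and \ref{lm_generic}, there are $u_r\in\Gamma_1$ of cost at most $80M^{2j+2}$ such that
\[
\nu(u_r)=M^j(p_r\alpha+q_r\alpha')
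\]
and the direction of $u_r$ commutes with none of the lines in $\Xi$. The new family is indexed by the Cartesian powers $Q_i^{M^2-1}$, and its members are
\[
W'(\zeta^1,\ldots,\zeta^{M^2-1})=\prod_{r=1}^{M^2-1}W(\zeta^r)\,u_r\,W(\zeta^r)^{-1}.
\]
They belong to $\Gamma_1$.

Let $(\zeta^r)_r$ and $(\tilde\zeta^r)_r$ be distinct, and put $h_r=W(\zeta^r)^{-1}W(\tilde\zeta^r)$. The quotient of the two corresponding members is a product of $\Gamma_1$-conjugates of the commutators $[u_r^{-1},h_r]$, one for each $r$. If $\zeta^r$ and $\tilde\zeta^r$ agree for almost all $i$, then $\varphi([u_r^{-1},h_r])=1$. Otherwise they are distinct, and this happens for at least one $r$. In that case, by $(R1)$ and $(R3)$, the valuation of the commutator lies in $\nu(u_r)+P_j$, and its direction is the bracket of the direction of $u_r$ with a line in $\Xi$.

The sets $\nu(u_r)+P_j$ are pairwise disjoint subsets of $P_{j+1}$. Hence the least of these valuations is attained only once. By $(R1)$ and $(R2)$, the new family is of level $j+1$.

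Its cost is at most $L_{j+1}:=M^2(2L_j+80M^{2j+2})$. Starting from $L_0=1$, we find
\[
\frac{L_{j+1}}{(2M^2)^{j+1}}=\frac{L_j}{(2M^2)^j}+\frac{40M^2}{2^j},
\]
so that $L_j\le(1+80M^2)(2M^2)^j$. The bound on $|Q_i|$ is clear.
\end{proof}

\subsection{Proof of Proposition \ref{pr_isol}}

Take the family of level $J$ given by Lemma \ref{lm_family}. By \eqref{eq_m}, its cost is at most $m/2$. For large $i$, the group $\Ad(G)$ can be partitioned into at most $\exp((R+1)a_i\dim G)$ sets of diameter at most $e^{-Ra_i}$. By \eqref{eq_J}, there are therefore $\zeta_i\ne\zeta_i'$ in $Q_i$ such that
\[
w_i=W_i(\zeta_i)^{-1}W_i(\zeta_i')
\]
has depth at least $Ra_i$ at $t_i$. For the finitely many remaining $i$, we choose $\zeta_i,\zeta_i'$ arbitrarily.

Since $|w_i|\le mn_i$, the gap at $t_i$ shows that the depth is in fact greater than $ia_i$. For $h\le i$ and $i$ large, \eqref{eq_lip} and \eqref{eq_cluster} give
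\[
\|w_i(t_i^h)-1\|\le e^{-ia_i}+mn_ie^{-(R+1)a_i}\le e^{-Ra_i}.
\]
Now the gap at $t_i^h$ shows that $w_i$ has depth greater than $ia_i$ at $t_i^h$, too.

Hence $w=(w_i)$ satisfies $\Phi(w)=1$ at every point of $E$. The entries of $\Phi(w)-1$ belong to $I$, and so $\varphi(w)=1$. But $\zeta$ and $\zeta'$ are distinct, so $\nu(w)\in P_J$ and $\varphi(w)\ne1$. This contradiction proves the proposition.\qed

\section{The dimension of the exceptional set}\label{sc_proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
By Section \ref{sc_coord}, it is enough to show that the exceptional points of a given slice $U$ form a set of dimension $0$.

Let $\gamma\in(0,1)$ be rational, let $m$ be one of the integers that Proposition \ref{pr_isol} provides for $\gamma$, and put $R=m^\gamma$. Denote by $X(a,K)$ the set of $t\in U$ that satisfy $\Delta_t(a)\le e^{\sqrt a}$ and have an $(m,R,K)$-gap at scale $a$. Let $X_{\gamma,m}$ consist of the points that, for every $K$, belong to $X(a,K)$ for infinitely many integers $a>0$.

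The conclusion of Proposition \ref{pr_gap} remains true if we increase $\gamma$. Therefore every exceptional point of $U$ lies in one of the countably many sets $X_{\gamma,m}$. It remains to show that each of them has dimension $0$.

Let $s>0$. Choose $A$ such that $sA>b(R+1)$, and let $K$ be given by Proposition \ref{pr_isol}. For $a\ge K$, partition $U$ into at most $Ce^{b(R+1)a}$ sets of diameter at most $e^{-(R+1)a}$. Consider the points of $X(a,K)$ that lie in one of these sets and have a given value of $\Delta_t(a)$. By Proposition \ref{pr_isol}, a maximal $e^{-Aa}$-separated set of such points has fewer than $K$ elements. Consequently, $X(a,K)$ is covered by at most
\[
CKe^{\sqrt a+b(R+1)a}
\]
balls of radius $e^{-Aa}$. The series $\sum_ae^{\sqrt a+b(R+1)a-sAa}$ converges. Hence the set of points that belong to $X(a,K)$ for infinitely many $a$ has $s$-dimensional Hausdorff measure zero. It contains $X_{\gamma,m}$, and $s$ was arbitrary.
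\end{proof}

\begin{proof}[Proof of Theorem \ref{th_one}]
Let $\ZZ_G$ be the set of conjugacy classes of the first entries of all exceptional tuples, of any length. The projections $G^k/G\to G/G$ are Lipschitz, so $\ZZ_G$ has dimension $0$ by Theorem \ref{th_main}.

Suppose that the class of $x=w(g)$ is not in $\ZZ_G$. Then the tuple $g'=(x,g_1,\ldots,g_k)$ is not exceptional. Since $\ell_g(\delta)\le\max(1,|w|)\,\ell_{g'}(\delta)$, neither is $g$.
\end{proof}

\section{Walks in Euclidean space}\label{sc_euclid}

We write an isometry of $\R^d$ as $x\mapsto v+\theta x$, and we measure distances between rotations by the operator norm on $\R^d$. The following proposition shows that the translation parts affect the exponent in no way. For spectral gaps, the corresponding passage from rotations to isometries is due to Lindenstrauss and Varj\'u \cite{LV}.

\begin{prp}\label{pr_euclid}
Let $d\ge2$. Let $(v_i,\theta_i)$, $1\le i\le k$, be isometries with no common fixed point such that the $\theta_i$ generate a dense subgroup of $\SO(d)$. There is $C$ such that the following holds. Suppose that $n\ge1$ and that the words of length at most $n$ in the $\theta_i$ are $\delta$-dense in $\SO(d)$. Then every $(v_0,\theta_0)$ with $|v_0|\le1$ and $\theta_0\in\SO(d)$ is approximated within $Cn\delta$, in both components, by a word of length at most $Cn$.
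\end{prp}
\begin{proof}
Write $v(w)$ and $\theta(w)$ for the two components of the value of $w\in F$. Then $v(ww')=v(w)+\theta(w)v(w')$ and $|v(w)|\le C|w|$. The isometries have no common fixed point, and the rotations have no common non-zero fixed vector. Hence the linear map $(s,\xi)\mapsto(sv_i+\theta_i\xi-\xi)_i$ on $\R\times\R^d$ is injective, and
\[
\max_i|v_i+\theta_i\xi-\xi|\ge c(1+|\xi|)\qquad(\xi\in\R^d).
\]

Choose a Borel map $\sigma:\SO(d)\to F$ with $|\sigma(x)|\le n$ and $\|\theta(\sigma(x))-x\|\le\delta$. Among the words $z$ with $|z|\le3n$ and $\|\theta(z)-1\|\le2\delta$, take one for which $T=|v(z)|$ is largest. We apply Lemma \ref{lm_cocycle} to the cocycle $v$. For $w=s_i$ it gives $T\ge c(1+|\xi|)$. For $|w|\le n$ it then gives $|v(w)|\le T+2|\xi|\le CT$.

Put $w_0=\sigma(\theta_0)$. By the above, $|v_0-v(w_0)|\le NT$ for an integer $N\ge2$ that is independent of $n$ and $\delta$. The sums of $N$ vectors of length $T$ fill the ball of radius $NT$. Hence there are $x_1,\ldots,x_N\in\SO(d)$ such that
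\[
v_0-v(w_0)=x_1v(z)+\ldots+x_Nv(z).
\]
The words $z_r=\sigma(x_r)z\sigma(x_r)^{-1}$ satisfy $\|\theta(z_r)-1\|\le2\delta$ and
\[
v(z_r)=\theta(\sigma(x_r))v(z)+(1-\theta(z_r))v(\sigma(x_r))=x_rv(z)+O(n\delta).
\]
Therefore $z_1\cdots z_Nw_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_euclid}]
We take $x_0$ as the origin. The Lie algebra of $\SO(d)$ is simple for $d=3$ and $d\ge5$. By Theorem \ref{th_one}, Proposition \ref{pr_euclid} applies to the support of $\mu$ with
\[
\delta=\exp(-2l^{1-\eta}),\qquad n=l^{1-\eta+o(1)},
\]
where we assume, as we may, that $\eta<1$. For large $l$ we have $Cn\le l$ and $Cn\delta\le\exp(-l^{1-\eta})$. Since $\mu$ is symmetric and charges the identity, the point $v(w)$ lies in the support of $Y_l$ whenever $|w|\le l$. The theorem follows.
\end{proof}

\end{document}
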